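\documentclass[a4paper,reqno]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsfonts,amsthm,dsfont}
\usepackage[colorlinks, linkcolor={blue}, citecolor={red}]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand\1{{\mathds 1}}
\def\C{{\mathbb C}}
\def\E{{\mathbb E}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\be{{\mathbf e}}
\def\rd{{\mathrm{d}}}
\def\re{{\mathrm{e}}}
\def\ri{{\mathrm{i}}}
\def\cA{{\mathcal A}}
\def\cG{{\mathcal G}}
\def\cN{{\mathcal N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\WS}{\mathbb{K}}
\newcommand{\BZ}{{\mathbb{K}^*}}
\newcommand{\bra}{\langle}
\newcommand{\ket}{\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\Ran}{\operatorname{Ran}}
\def\bulk{{\rm bulk}}

\title[Localization of edge states]{Localization of edge states in periodic systems cut at an angle}
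\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study periodic Schrödinger operators in dimension $d \ge 2$, with Dirichlet conditions on an arbitrary hyperplane. For bounded potentials, the density of edge states is comparable to the Lebesgue measure inside every bulk gap. For analytic potentials, we determine the nature of the edge spectrum in the gap above an isolated first band. It is pure point, with exponentially localized eigenfunctions, for every Diophantine cut. In dimension two, it is purely singular for every irrational slope, and generically singular continuous.
\end{abstract}

\maketitle

\section{Introduction}

We investigate the edge spectrum of a crystal which is cut along a hyperplane. Let $d \ge 2$, let $V$ be a real, bounded, $\Z^d$-periodic potential, and let $R$ be a rotation. The potential $V_R(x) := V(R^{-1}x)$ is periodic for the lattice $\Lambda := R\Z^d$, with unit cell $\WS := R[0,1)^d$. The crystal cut at the position $t \in \R$ is described by
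\[
    H^D(t) := -\Delta + V_R(\cdot + t\be_1) \quad \text{on $L^2(\R^d_+)$}, \qquad \R^d_+ := \R_+ \times \R^{d-1},
\]
with Dirichlet boundary conditions. We denote its spectral projections by $P_t(I)$. For $m \in \Lambda$ we write $m = m_1 \be_1 + m'$ with $m' \perp \be_1$, and we call the cut \emph{incommensurate} if $\Lambda_1 := \{m_1 : m \in \Lambda\}$ is dense in $\R$. If $d = 2$ and $R$ is the rotation of angle $\theta$, this means that $\tan\theta$ is irrational.

Let $\sigma_\bulk$ and $\cN(E)$ be the spectrum and the integrated density of states of the bulk operator $H := -\Delta + V_R$ on $L^2(\R^d)$, and let $\Sigma := \inf \sigma_\bulk$. A \emph{gap} $g$ is a bounded component of $\R \setminus \sigma_\bulk$. On $g$, the function $\cN$ equals the number $\cN(g) \ge 1$ of Bloch bands below $g$.

Building on work of Hempel and Kohlmann~\cite{HK1,HK2}, Gontier~\cite{G} proved that $\sigma(H^D) = [\Sigma,\infty)$ for incommensurate cuts in dimension two. He left open the nature of the spectrum which fills the gaps, and in particular whether it can be pure point. We first make his theorem quantitative in all dimensions, and then turn to this question.

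For a bounded Borel set $I$, with $(t,y) \in \R \times \R^{d-1}$ running over $\WS$, we set
\begin{align*}
    \nu(I) & := \int_\WS \int_0^\infty P_t(I)\big((x_1,y),(x_1,y)\big) \, \rd x_1 \, \rd t \, \rd y, \\
    \Pi(I) & := \int_\WS \partial_{x_1}\partial_{z_1} P_t(I)(x,z)\big|_{x = z = (0,y)} \, \rd t \, \rd y .
\end{align*}
Inside a gap, $\nu$ is the mean number of edge states per unit area of the cut. The measure $\Pi$ is the mean pressure that the states exert on the cut.

\begin{theorem} \label{th:filling}
    For every rotation $R$, we have $\Pi(\rd E) = \cN(E) \, \rd E$ on the whole real line. For every compact interval $J$ in a gap, there is $C \ge 1$ independent of $R$ such that
    \[
        C^{-1} |I| \le \nu(I) \le C |I| \quad \text{for all Borel sets $I \subset J$}.
    \]
    If the cut is incommensurate, then $\sigma(H^D(t)) = [\Sigma,\infty)$ for all $t \in \R$.
\end{theorem}

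For energies in a gap and regular potentials, the relation between the pressure and $\cN$ is due to Kellendonk~\cite{K}, who used $K$-theory. Its one-dimensional analogue goes back to Johnson and Moser~\cite{JM}. Our proof is probabilistic, and covers all energies and all bounded potentials.

The nature of the spectrum depends on the arithmetic of the cut. Assume that $m_1 \neq 0$ for all $m \in \Lambda \setminus \{0\}$, and set
\begin{gather*}
    \omega(K) := \min \{ |m_1| : m \in \Lambda, \ 0 < |m| \le K \}, \\
    \beta_- := \liminf_{K \to \infty} \frac{-\log \omega(K)}{K}, \qquad
    \beta_+ := \limsup_{K \to \infty} \frac{-\log \omega(K)}{K}.
\end{gather*}
We have $\beta_+ = 0$ when the cut is Diophantine, that is when $\omega(K) \ge cK^{-r}$ for some $c, r > 0$. This holds for almost every $R$. Our main result is the following.

\begin{theorem} \label{th:main}
    Let $V$ be real-analytic, let $g$ be a gap with $\cN(g) = 1$, and assume that $m_1 \ne 0$ for all $m \in \Lambda \setminus \{0\}$.

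    {\rm (i)} If $\beta_- = 0$, then for all $t \in \R$, the operator $H^D(t)$ has no absolutely continuous spectrum in $g$.

    {\rm (ii)} If $\beta_+ = 0$, then for all $t \in \R$, the spectrum of $H^D(t)$ in $g$ is pure point, simple, and dense. More precisely, there are a real-analytic function $T : g \to \R$ with $T' > 0$ and functions $(\psi_E)_{E \in g}$ such that, for all $t$, the eigenvalues in $g$ are
    \[
        E_m = T^{-1}(t - m_1), \qquad m \in \Lambda, \quad t - m_1 \in T(g),
    \]
    and the corresponding eigenfunctions $\psi_{E_m}(\cdot - m')$ form an orthonormal basis of $\Ran P_t(g)$. For every compact $J \subset g$, there are $C, \alpha > 0$ such that $\| \re^{\alpha|x|} \psi_E \|_{L^2} \le C$ for all $E \in J$, and
    \begin{equation} \label{eq:dynamical}
        \sup_{s,t \in \R} \big\| \1_{B(x,1)} \, \re^{-\ri s H^D(t)} P_t(J) \, \1_{B(z,1)} \big\| \le C \re^{-\alpha|x-z|}, \qquad x, z \in \R^d_+.
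    \end{equation}
\end{theorem}

Thus the states which fill the gap do not propagate along the cut. No smallness or tight-binding assumption is made. A gap with $\cN(g) = 1$ exists exactly when the first band is isolated, for instance for $V = \lambda \sum_j \cos(2\pi x_j)$ with $\lambda$ large. In dimension two, part (i) applies to every irrational slope, while part (ii) does require an arithmetic condition.

\begin{theorem} \label{th:2d}
    Let $d = 2$, let $V$ be real-analytic, and let $\cN(g) = 1$. If $\tan\theta$ is irrational, the spectrum of $H^D(t)$ in $g$ is purely singular for all $t$. For almost every $\theta$, it is pure point for all $t$. For $\theta$ in a dense $G_\delta$ set, it is purely singular continuous for almost every $t$.
\end{theorem}

To our knowledge, these are the first results on the spectral type for this model; see the recent discussion by Amenoagbadji and Weinstein~\cite{AW}. The known results concern the opposite behavior, in systems which break time-reversal symmetry. There, a non-zero bulk index forces absolutely continuous edge spectrum~\cite{BW,BY}, and edge states which are quasi-periodic along Diophantine honeycomb domain walls are announced in~\cite{AW}.

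The mechanism behind Theorem~\ref{th:main} is that edge energies increase with $t$. This relates the problem to quasi-periodic operators with monotone potentials. For these, localization is known in the exactly solvable Maryland models~\cite{FP,S85,BBP}, at small hopping~\cite{BLS}, and in dimension one~\cite{JK}. As in the Maryland model, our proof ends with a cohomological equation. To reach it, we fix the energy and regard $t$ as the spectral parameter. We then linearize in $t$, an idea taken from the theory of self-adjoint operator functions~\cite{VM,LMM}. The main new step is that the linearized problem has at most $\cN(g)$ components per quasi-momentum. For $\cN(g) = 1$, it is therefore a scalar first-order operator on the Brillouin zone. This operator plays a role similar to that of the center of the dual cocycle for lattice quasi-periodic operators~\cite{GJY,LWYZ}.

\begin{remark}
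    We do not determine the spectral type when $\cN(g) \ge 2$, or when $V$ is not analytic. Our proofs use the Dirichlet condition in an essential way.
\end{remark}

\section{Background}

From now on we write $V$ for $V_R$, and set $V_t := V(\cdot + t\be_1)$ and $\tau_a u := u(\cdot - a)$. Scalar products are antilinear on the left, norms without subscript are $L^2$ or operator norms, and functions on $\R^d_+$ are extended by zero. The positive constants $c$, $C$ and $\alpha$ may change from line to line.

\subsection{Bulk Hamiltonian}

Let $\BZ := \R^d / 2\pi\Lambda$ be the Brillouin zone, with its normalized measure $\rd k$. The Bloch transform $u_k := \sum_{m \in \Lambda} \re^{\ri k \cdot m} \tau_m u$ is unitary from $L^2(\R^d)$ to $\int^\oplus_\BZ L^2(\WS) \, \rd k$, and
\begin{equation} \label{eq:Bloch}
    (\tau_m u)_k = \re^{-\ri k \cdot m} u_k, \qquad
    \bra f_k, u_k \ket = \sum_{m \in \Lambda} \re^{-\ri k \cdot m} \bra \tau_m f, u \ket .
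\end{equation}
It decomposes $H$ into fibers $H_k$ with eigenvalues $\eps_{1k} \le \eps_{2k} \le \cdots$, which are Lipschitz in $k$. Exactly $\cN(g)$ of them lie below a gap $g$. We will use the form
\[
    q_E(u,v) := \int \nabla \overline{u} \cdot \nabla v + (V - E) \overline{u} v .
\]

\subsection{Dirichlet Hamiltonian}

The operators $H^D(t)$ have the common domain $H^2 \cap H^1_0(\R^d_+)$, and satisfy
\begin{equation} \label{eq:covariance}
    H^D(t + m_1) = \tau_{m'} H^D(t) \tau_{m'}^*, \qquad m \in \Lambda.
\end{equation}
We denote by $\gamma u := \partial_1 u|_{x_1 = 0}$ the normal derivative on the cut.

\begin{lemma} \label{lem:trace}
    Let $J$ be a compact interval in a gap. There is $C$ independent of $R$ such that, for all $t \in \R$, $E \in J$ and $u \in H^2 \cap H^1_0(\R^d_+)$, and with $f := (H^D(t) - E)u$,
    \begin{equation} \label{eq:trace}
        \| u \|_{H^1} \le C ( \| \gamma u \| + \| f \| ), \qquad \| \gamma u \| \le C ( \| u \| + \| f \| ).
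    \end{equation}
    If $V$ is of class $C^1$, we also have
    \begin{equation} \label{eq:Rellich}
        \bra u, (\partial_1 V_t) u \ket = \| \gamma u \|^2 - 2 \Re \bra \partial_1 u, f \ket \ge c \| u \|^2 - C \| f \|^2.
    \end{equation}
\end{lemma}

\begin{proof}
    On the whole space, we have $(-\Delta + V_t - E) u = f - \delta(x_1) \gamma u$. The first bound follows, since the bulk resolvent maps $H^{-1}(\R^d)$ to $H^1(\R^d)$. The second one is the trace theorem together with the $H^2$ estimate for the Dirichlet Laplacian. Integrating by parts, we get
    \[
        2 \Re \bra \partial_1 u, -\Delta u \ket = \| \gamma u \|^2, \qquad
        2 \Re \bra \partial_1 u, (V_t - E) u \ket = - \bra u, (\partial_1 V_t) u \ket,
    \]
    which is the (Rellich) identity in~\eqref{eq:Rellich}. The inequality follows from the first bound in~\eqref{eq:trace}.
\end{proof}

\subsection{Complex translations}

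If $V$ is real-analytic, the map $t \mapsto V_t \in L^\infty$ has a bounded holomorphic extension to a strip around $\R$. This defines $H^D(t)$ in that strip.

\begin{lemma} \label{lem:complex}
    Let $V$ be real-analytic, and let $J$ be a compact interval in a gap. There is $\eta \in (0,1)$ such that
    \begin{equation} \label{eq:resolvent}
        \big\| (H^D(t + \ri y) - E - \ri \eps)^{-1} \big\| \le \frac{C}{|y| + |\eps|}
    \end{equation}
    whenever $t \in \R$, $E \in J$, $|y|, |\eps| \le \eta$, $y \eps \le 0$ and $(y,\eps) \neq 0$. In addition, there is $\alpha \in (0,1)$ such that, for $\Im t = \pm\eta$, for $z$ in a complex neighborhood of $J$, and for all $m \in \Lambda$,
    \begin{equation} \label{eq:CT}
        \big| \bra v, (H^D(t) - z)^{-1} w \ket \big| \le C \re^{-\alpha|m|} \, \| \re^{\alpha|x - m|} v \| \, \| \re^{\alpha|x|} w \|.
    \end{equation}
\end{lemma}

\begin{proof}
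    Let $L := H^D(t + \ri y) - E - \ri\eps$ and $\| u \| = 1$. If $\| Lu \| > \eta$, then $\| Lu \| \ge (|y| + |\eps|)/2$. Otherwise $\| (H^D(t) - E) u \| \le C\eta$, so $\bra u, (\partial_1 V_t) u \ket \ge c$ for $\eta$ small, by~\eqref{eq:Rellich}. Since $y$ and $-\eps$ have the same sign,
    \[
        \| Lu \| \ge | \Im \bra u, Lu \ket | = \big| y \bra u, (\partial_1 V_t) u \ket - \eps + O(y^2) \big| \ge c (|y| + |\eps|).
    \]
    The same bound holds for $L^*$, which proves~\eqref{eq:resolvent}.

    For $\Im t = \pm \eta$ and $z$ near $J$, the resolvent is then uniformly bounded from $L^2$ to $H^2$. Conjugating by $\re^{\xi \cdot x}$ adds the term $2\xi \cdot \nabla - |\xi|^2$ to $H^D(t)$. By the Combes--Thomas argument~\cite{CT}, the operator $\re^{\xi \cdot x}(H^D(t) - z)^{-1} \re^{-\xi \cdot x}$ is uniformly bounded for $|\xi| \le \alpha$, with $\alpha$ small. Taking $\xi = \alpha m/|m|$ (and $\xi = 0$ if $m = 0$) gives~\eqref{eq:CT}.
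\end{proof}

\section{Averaging over the position of the cut}

\subsection{The density of edge states}

We prove Theorem~\ref{th:filling}. In this subsection, $V$ is only bounded.

Let $B$ be either $P_t(I)$ with $I$ bounded, or $\re^{-sH^D(t)}$ with $s > 0$. Since the heat semigroup maps $L^2$ to $L^\infty$, so do $B$ and $\Delta B$. By elliptic regularity, $B$ is bounded from $L^2$ to $C^{1,1/2}(\overline{\R^d_+})$. It therefore has a real symmetric kernel, and $x \mapsto B(\cdot,x) \in L^2$ is $C^1$ up to the cut, where it vanishes. In particular, the integrands defining $\nu(I)$ and $\Pi(I)$ are $\| P_t(I)(\cdot,x) \|^2$ and $\| \partial_{x_1} P_t(I)(\cdot,x) \|^2$.

\medskip

{\bf Step 1. The pressure.} Fix $s > 0$. By the spectral theorem,
\begin{align}
    \int \re^{-sE} \, \Pi(\rd E) & = \int_\WS \big\| \partial_{x_1} \re^{-sH^D(t)/2}(\cdot,x) |_{x = (0,y)} \big\|^2 \, \rd t \, \rd y \notag \\
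    & = \int_\WS \lim_{h \to 0^+} h^{-2} \re^{-sH^D(t)}\big((h,y),(h,y)\big) \, \rd t \, \rd y. \label{eq:Laplace}
\end{align}
Let $b = (b_1,b')$ be the Brownian bridge from $0$ to $0$ in time $s$, for the generator $\Delta$. The event $\Omega_h := \{ \min b_1 > -h \}$ has probability $1 - \re^{-h^2/s}$. Set
\[
    \Phi(b) := (4\pi s)^{-d/2} \int_\WS \exp \Big( - \int_0^s V(x + b(r)) \, \rd r \Big) \rd x .
\]
This functional is bounded. It is continuous for the uniform norm, because translations are continuous in $L^1(\R^d/\Lambda)$. It is unchanged when the loop $b$ is translated in space, or shifted cyclically in time. The Feynman--Kac formula gives
\begin{gather*}
    \E[\Phi(b)] = \int_\WS \re^{-sH}(x,x) \, \rd x = \int \re^{-sE} \, \rd \cN(E), \\
    \E[\Phi(b) \1_{\Omega_h}] = \int_\WS \re^{-sH^D(t)}\big((h,y),(h,y)\big) \, \rd t \, \rd y,
\end{gather*}
and shows that the last integrand is at most $Ch^2$. By dominated convergence, \eqref{eq:Laplace} equals $s^{-1} \lim_{h \to 0} \E[\Phi(b) \,|\, \Omega_h]$.

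We now use two classical results. First, the bridge $b_1$ conditioned on $\Omega_h$ converges in law, as $h \to 0$, to the Brownian excursion $\mathfrak{e}$~\cite{DIM,Bl}. The limit is thus $\E[\Phi(\mathfrak{e},b')]$, with $\mathfrak{e}$ independent of $b'$. Second, if $b_1$ is shifted cyclically to start at its minimum, and this minimum is subtracted, the result has the law of $\mathfrak{e}$~\cite{V}. We apply the same time shift to $b'$, and subtract its new starting point. This operation preserves the law of $b'$ conditionally on $b_1$. The invariance of $\Phi$ gives $\E[\Phi(\mathfrak{e},b')] = \E[\Phi(b)]$, hence
\[
    \int \re^{-sE} \, \Pi(\rd E) = \frac1s \int \re^{-sE} \, \rd \cN(E) = \int \re^{-sE} \cN(E) \, \rd E .
\]
Since this holds for all $s > 0$, we get $\Pi(\rd E) = \cN(E) \, \rd E$.

\medskip

{\bf Step 2. Comparing $\nu$ and $\Pi$.} Let $p(t,y;x_1,z)$ be the kernel of $\gamma P_t(I)$, where $y, z \in \R^{d-1}$. By~\eqref{eq:covariance}, the function $(t,y) \mapsto p(t,y;x_1,y+z)$ is $\Lambda$-periodic for fixed $(x_1,z)$. Translating $y$ by $-z$, we obtain
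\begin{align*}
    \Pi(I) & = \int_{\R^d_+} \int_\WS |p(t,y;x_1,y+z)|^2 \, \rd t \, \rd y \, \rd x_1 \rd z \\
    & = \int_{\R^d_+} \int_\WS |p(t,y-z;x_1,y)|^2 \, \rd t \, \rd y \, \rd x_1 \rd z
    = \int_\WS \int_0^\infty \| \gamma u_{t,x_1,y} \|^2 \, \rd x_1 \, \rd t \, \rd y,
\end{align*}
where $u_{t,x_1,y} := P_t(I)(\cdot,(x_1,y))$ belongs to $\Ran P_t(I)$. The same formula without $\gamma$ gives $\nu(I)$. If $I \subset J$ has small enough diameter, \eqref{eq:trace} shows that $c \| u \| \le \| \gamma u \| \le C \| u \|$ on $\Ran P_t(I)$. So $\nu(I)$ is comparable to $\Pi(I) = \cN(g) |I|$. The case of a general $I \subset J$ follows by additivity.

\medskip

{\bf Step 3. The spectrum.} The map $t \mapsto H^D(t)$ is strongly resolvent continuous. If $\Lambda_1$ is dense, \eqref{eq:covariance} shows that $H^D(t')$ is a strong resolvent limit of operators which are unitarily equivalent to $H^D(t)$. Hence $\sigma(H^D(t')) \subset \sigma(H^D(t))$ for all $t, t'$, and the spectrum does not depend on $t$. It must then contain the support of $\Pi$, which is $[\Sigma,\infty)$. Since $H^D(t) \ge \Sigma$, Theorem~\ref{th:filling} is proved.

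\subsection{Edge states at a fixed energy}

In the rest of the paper, $V$ is real-analytic. Let $\cA$ be the space of holomorphic maps $F : \{ |\Im t| < 1 \} \to L^2(\R^d_+)$ such that $\| \re^{|x|} F(t) \| \le C\re^{-c|t|^2}$ for some $c, C > 0$ depending on $F$. It is stable under multiplication by $t$ and by $\re^{\ri \xi t}$, under $F \mapsto \overline{F(\bar t)}$, and under the lattice action
\[
    (U_m F)(t) := \tau_{m'} F(t - m_1), \qquad m \in \Lambda.
\]
It contains $\re^{-t^2} v$ for all compactly supported $v \in L^2(\R^d_+)$. For a function $f$ on $\R^d$, we set $f^\flat(t) := f(\cdot + t\be_1)|_{\R^d_+}$, so that $U_m f^\flat = (\tau_m f)^\flat$. Finally, $\cG$ is the linear span of the Gaussians $\re^{-|x-a|^2}$, $a \in \R^d$. For $f \in \cG$, the map $f^\flat$ is holomorphic and bounded in the strip.

\begin{lemma} \label{lem:forms}
    Let $g$ be a gap, let $G \in \cA$, and let either $F \in \cA$ or $F = f^\flat$ with $f \in \cG$. There is a real-analytic function $E \mapsto [F,G]_E$ on $g$ such that
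    \begin{equation} \label{eq:def_form}
        \int_\R \bra F(t), P_t(I) G(t) \ket \, \rd t = \int_I [F,G]_E \, \rd E
    \end{equation}
    for all Borel sets $I \subset g$. For $E$ in a complex neighborhood of a compact interval $J \subset g$, we have
    \begin{equation} \label{eq:decay}
        \big| [U_m F, G]_E \big| \le C_F \re^{-\alpha|m|} \| G \|_*, \qquad
        \| G \|_* := \sum_\pm \int_{\R \pm \ri\eta} \re^{|t|} \| \re^{|x|} G(t) \| \, |\rd t|,
    \end{equation}
    where the neighborhood, $\alpha$ and $\eta$ do not depend on $F$ and $G$. In addition,
    \begin{equation} \label{eq:Wegner}
        \int_j^{j+1} \| P_t(I) v \|^2 \, \rd t \le C |I| \, \| v \|^2, \qquad j \in \Z, \quad I \subset J, \quad v \in L^2(\R^d_+).
    \end{equation}
\end{lemma}

\begin{proof}
    The left side of~\eqref{eq:def_form} is a finite complex measure, with Stieltjes transform
    \[
        z \mapsto \int_\R \bra F(\bar t), (H^D(t) - z)^{-1} G(t) \ket \, \rd t.
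    \]
    Apply Lemma~\ref{lem:complex} to a slightly larger interval than $J$. For $z$ near $J$ with $\pm\Im z > 0$, we can move the contour to $\R \mp \ri\eta$, and the resulting integrals are holomorphic in a full neighborhood of $J$. The Stieltjes inversion formula gives~\eqref{eq:def_form}, with
    \begin{equation} \label{eq:contour}
        [F,G]_E = \frac{1}{2\ri\pi} \Big( \int_{\R - \ri\eta} - \int_{\R + \ri\eta} \Big) \bra F(\bar t), (H^D(t) - E)^{-1} G(t) \ket \, \rd t .
    \end{equation}
    For both types of $F$, we have $\| \re^{\alpha|x-m|} (U_m F)(t) \| \le C_F \re^{|t|}$ in the strip, so~\eqref{eq:decay} follows from~\eqref{eq:CT}. The derivation of~\eqref{eq:contour} did not use the weight $\re^{|x|}$. We may therefore apply it to $F = G = \re^{-(t-j)^2} v$, which gives~\eqref{eq:Wegner}.
\end{proof}

By~\eqref{eq:def_form} and~\eqref{eq:covariance}, $[\cdot,\cdot]_E$ is a non-negative Hermitian form on $\cA$ for each $E \in g$. It is invariant under $U_m$ and under multiplication by $\re^{\ri\xi t}$, $\xi \in \R$, and multiplication by $t$ is symmetric for it. By analogy with~\eqref{eq:Bloch}, we define
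\[
    \Gamma_{F,G}(k,E) := \sum_{m \in \Lambda} \re^{-\ri k \cdot m} [U_m F, G]_E .
\]
By~\eqref{eq:decay}, this function is holomorphic and bounded by $C_F \| G \|_*$ in a fixed complex neighborhood of $\BZ \times J$. For real $(k,E)$, it is a non-negative Hermitian form on $\cA$, and its integral in $k$ is $[F,G]_E$. From the definition of $U_m$, we get, for $F, G \in \cA$,
\begin{gather}
    \Gamma_{F,U_m G} = \re^{-\ri k \cdot m} \Gamma_{F,G}, \qquad
    \Gamma_{F,tG} = \Gamma_{tF,G} + \ri \partial_{k_1} \Gamma_{F,G}, \label{eq:rules} \\
    \Gamma_{\re^{\ri\xi t}F, \re^{\ri\xi t}G}(k,E) = \Gamma_{F,G}(k - \xi\be_1,E). \label{eq:flow}
\end{gather}
The key property of these forms is the following.

\begin{lemma} \label{lem:rank}
    For all $k \in \BZ$ and $E \in g$, the form $(F,G) \mapsto \Gamma_{F,G}(k,E)$ on $\cA$ has rank at most $\cN(g)$.
\end{lemma}

The idea is the one behind the Morse index theorem. Take two edge states of energy $E$, attached to two parallel cuts of the same crystal. The one with the smaller support is a test function for the other, so $q_E$ vanishes on the span of all such states. In each Bloch fiber, a subspace on which $q_E$ vanishes has dimension at most $\cN(g)$. Since we do not know yet that square-integrable edge states exist, the proof uses spectral projections instead. It is given in Appendix~\ref{append:rank}.

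\subsection{Reduction to a first-order operator}

\begin{lemma} \label{lem:reduction}
    Assume that $\cN(g) = 1$, and that $m_1 \neq 0$ for all $m \in \Lambda \setminus \{0\}$. Each $E_0 \in g$ is interior to a compact interval $J \subset g$ for which there are a real function $A(k,E)$ and a linear map $\cA \ni G \mapsto \widehat G(k,E)$ with the following properties.

    {\rm (a)} The functions $A$ and $\widehat G$ are holomorphic and bounded in a fixed complex neighborhood of $\BZ \times J$, with $|\widehat G| \le C \| G \|_*$. We have $\widehat{U_m G} = \re^{-\ri k \cdot m} \widehat G$, and there is $F \in \cA$ with $\widehat F > 0$ on $\BZ \times J$.

    {\rm (b)} Let $D_E := \ri \partial_{k_1} + A(\cdot,E)$, which is self-adjoint on $L^2(\BZ)$. For all Borel sets $B \subset \R$ and $I \subset J$,
    \begin{equation} \label{eq:duality}
        \int_B \| P_t(I) G(t) \|^2 \, \rd t = \int_I \| \1_B(D_E) \widehat G(\cdot,E) \|^2 \, \rd E .
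    \end{equation}
\end{lemma}

\begin{proof}
{\bf Step 1. The form $[\cdot,\cdot]_{E_0}$ is not zero.} Suppose that it is. For compactly supported $v$ and $w$, set
\[
    h(t) := \re^{-t^2} \bra v, (H^D(t) - E_0)^{-1} w \ket, \qquad
    h_\pm(\xi) := \int_{\R \pm \ri\eta} \re^{\ri\xi t} h(t) \, \rd t .
\]
We have $|h_\pm(\xi)| \le C \re^{\mp\eta\xi} \| v \| \| w \|$. Formula~\eqref{eq:contour}, applied to $\re^{-t^2/2} v$ and $\re^{\ri\xi t - t^2/2} w$, gives $h_+ = h_-$. Hence $|h_+(\xi)| \le C \re^{-\eta|\xi|} \| v \| \| w \|$. For $0 < y < \eta/2$, we move the contour in $h_+$ to $\R + \ri y$, and Fourier inversion gives $|h(\ri y)| \le C \| v \| \| w \|$. So $(H^D(\ri y) - E_0)^{-1}$ stays bounded as $y \to 0^+$, and $H^D(0) - E_0$ is invertible. This contradicts Theorem~\ref{th:filling}.

\medskip

{\bf Step 2. Construction of $F$.} Consider the set of $k$ such that $\Gamma_{G,G}(k,E_0) > 0$ for some $G \in \cA$. It is open, non-empty by Step~1, and invariant under $k \mapsto k + \xi\be_1$ by~\eqref{eq:flow}. Our assumption on $\Lambda$ makes this flow minimal, so the set is all of $\BZ$. By compactness, and after taking real and imaginary parts, we find $F_1, \dots, F_r \in \cA$, real-valued for real $t$, such that the matrix $M(k) := (\Gamma_{F_i,F_j}(k,E_0))_{i,j}$ never vanishes. By Lemma~\ref{lem:rank}, its range is a line bundle over $\BZ$.

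This bundle is trivial, by the time-reversal argument used for Wannier functions~\cite{P}. Indeed, $V$ is real, so $M(-k) = \overline{M(k)}$. The map $k \mapsto -k$ acts as the identity on the torsion-free group $H^2(\BZ,\Z)$, while conjugation changes the sign of the first Chern class. This class is therefore zero.

Take a continuous unit section, and approximate it uniformly by a trigonometric polynomial $c(k)$ with components $c_j(k) = \sum_m c_{j,m} \re^{-\ri k \cdot m}$. Then $F := \sum_{j,m} c_{j,m} U_m F_j$ belongs to $\cA$, and $\Gamma_{F,F}(k,E_0) = \bra c(k), M(k) c(k) \ket > 0$ for all $k$. We choose $J$ so that $\Re \Gamma_{F,F}$ has a positive lower bound in a complex neighborhood of $\BZ \times J$, and we set
\[
    \widehat G := \frac{\Gamma_{F,G}}{\Gamma_{F,F}^{1/2}}, \qquad
    A := \frac{\Gamma_{F,tF} + \Gamma_{tF,F}}{2 \Gamma_{F,F}} .
\]
Property (a) follows.

\medskip

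{\bf Step 3. Multiplication by $t$.} Since $\Gamma$ has rank one, $\Gamma_{G,G'} = \overline{\widehat G} \, \widehat{G'}$ on $\BZ \times J$. The second identity in~\eqref{eq:rules} becomes
\[
    \widehat F \, \widehat{tG} = \overline{\widehat{tF}} \, \widehat G + \ri \partial_{k_1} (\widehat F \widehat G).
\]
Taking $G = F$ gives $\Im \widehat{tF} = \partial_{k_1} \widehat F$, and we have $\Re \widehat{tF} = A \widehat F$ by the definition of $A$. Substituting, we find $\widehat{tG} = D_E \widehat G$ for all $G \in \cA$.

Let $G_\xi := \re^{\ri\xi t} G$. The map $\xi \mapsto G_\xi$ is $C^1$ for the norm $\| \cdot \|_*$, so $\partial_\xi \widehat{G_\xi} = \ri D_E \widehat{G_\xi}$, that is $\widehat{G_\xi} = \re^{\ri\xi D_E} \widehat G$. We conclude that
\[
    \int_\R \re^{\ri\xi t} \| P_t(I) G(t) \|^2 \, \rd t = \int_I [G,G_\xi]_E \, \rd E = \int_I \bra \widehat G, \re^{\ri\xi D_E} \widehat G \ket \, \rd E .
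\]
The two sides of~\eqref{eq:duality} are thus finite measures in $B$ with the same Fourier transform.
\end{proof}

\section{Application to the nature of the edge spectrum}

\subsection{Rational angles}

Bloch theory alone does not exclude flat edge bands (see~\cite{HR} for the case of line defects). The next lemma does so for most positions of the cut. It is only needed for the last claim of Theorem~\ref{th:2d}.

\begin{lemma} \label{lem:rational}
    Let $d = 2$, $\tan\theta \in \Q$ and $\cN(g) = 1$. For all $t$ outside a countable set, $H^D(t)$ has no eigenvalue in $g$.
\end{lemma}

\begin{proof}
Write $g = (a,b)$. The lattice $\Lambda$ has a primitive vector $L\be_2$, and $\Lambda_1 = L^{-1}\Z$. Let $H^D_\kappa(t)$ be the fiber of $H^D(t)$ acting on the functions on $\R_+ \times (0,L)$ which are $\kappa$-quasi-periodic in $x_2$. After a gauge transformation, this family is analytic in $(\kappa,t)$. Its spectrum is $L^{-1}$-periodic in $t$, and is discrete in $g$~\cite[Section 2.3]{G}. Lemma~\ref{lem:trace} holds for $H^D_\kappa(t)$, with the same proof, as soon as $J$ avoids $\bigcup_{k_1} \sigma(H_{(k_1,\kappa)})$.

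\medskip

{\bf Step 1. Uniqueness of the edge state.} Fix $\kappa \in \R$ and $E \in g$. To a solution of $H^D_\kappa(t) \psi = E\psi$, we associate $u := \tau_{t\be_1} \psi$ on the tube $\R \times (0,L)$. If $u$ and $\tilde u$ are two such functions, for any two positions of the cut, then $q_E(u, \tilde u) = 0$ on the tube, since one is a test function for the equation of the other. This also applies to $u$ and $\tau_m \tilde u$.

We take the Bloch transform in the remaining direction,
\[
    u_k := \sum_{m \in \Lambda / L\Z\be_2} \re^{\ri k \cdot m} \tau_m u, \qquad k = (k_1,\kappa), \quad k_1 \in \R / 2\pi L\Z.
\]
All Fourier coefficients of $k_1 \mapsto \bra u_k, (H_k - E) \tilde u_k \ket$ vanish, the bracket being understood in the form sense. So this function is zero almost everywhere. Moreover, $(H_k - E) u_k$ is supported on the lines $x_1 \in t + L^{-1}\Z$, and
\begin{equation} \label{eq:layer}
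    (H_k - E) u_k = - \delta(x_1 - t) \gamma\psi \quad \text{for} \quad |x_1 - t| < L^{-1}.
\end{equation}
By~\eqref{eq:trace}, $\gamma\psi$ determines $\psi$. Hence two eigenfunctions with different positions in $[0,L^{-1})$, or two independent ones with the same position, give independent functions $u_k$ and $\tilde u_k$. This is impossible, because $H_k - E$ is positive on a subspace of codimension one. So $E \in \sigma(H^D_\kappa(t))$ for at most one $t \in \R / L^{-1}\Z$, and it is then a simple eigenvalue.

\medskip

{\bf Step 2. Flat bands.} The set of $(\kappa,E,t) \in \R \times g \times (\R/L^{-1}\Z)$ with $E \in \sigma(H^D_\kappa(t))$ is closed, and we may assume that it is not empty. By~\eqref{eq:Rellich}, a simple eigenvalue with normalized eigenfunction $\psi$ has the $t$-derivative $\| \gamma\psi \|^2 > 0$. By the implicit function theorem and the compactness of the circle, the projection of this set on $\R \times g$ is both open and closed. The set is thus the graph of an analytic map $T : \R \times g \to \R/L^{-1}\Z$, and
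\[
    \partial_E T(\kappa,E) = \| \gamma\psi_{\kappa,E} \|^{-2},
\]
where $\psi_{\kappa,E}$ is the normalized eigenfunction.

If $E$ is an eigenvalue of $H^D(t)$, then $T(\kappa,E) = t$ for $\kappa$ in a set of positive measure, hence for all $\kappa$. If the lemma fails, this happens for uncountably many $E$, so $\partial_\kappa T \equiv 0$ by analyticity. In that case, $\| \gamma\psi_{\kappa,E} \|$ is independent of $\kappa$ for all $E \in g$. We now show that this is false for $E$ close to $a$.

\medskip

{\bf Step 3. The bottom of the gap.} In dimension two, each band function reaches its maximum at finitely many points of $\BZ$~\cite[Theorem 2.1]{FK}. So there is $\kappa_0$ with $\max_{k_1} \eps_{1,(k_1,\kappa_0)} < a$. By~\eqref{eq:trace}, $\| \gamma\psi_{\kappa_0,E} \| \ge c$ as $E \to a^+$.

Now take $\kappa$ with $\max_{k_1} \eps_{1,(k_1,\kappa)} = a$, and let $\psi = \psi_{\kappa,E}$ with $E \le (a+b)/2$. Split $u_k = u_k^- + u_k^+$, where $u_k^-$ is the projection on the first eigenfunction of $H_k$. By Step~1,
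\[
    c \| u_k^+ \|_{H^1}^2 \le \bra u_k^+, (H_k - E) u_k^+ \ket = (E - \eps_{1k}) \| u_k^- \|^2 .
\]
Together with~\eqref{eq:layer}, this gives
\[
    \| \gamma\psi \|_{H^{-1/2}}^2 \le C \| (H_k - E) u_k \|_{H^{-1}}^2 \le C (E - \eps_{1k}) \| u_k \|^2 .
\]
The mean of $\| u_k \|^2$ over $k_1$ is $\| \psi \|^2 = 1$, so
\[
    \| \gamma\psi \|_{H^{-1/2}}^2 \int_0^{2\pi L} \frac{\rd k_1}{E - \eps_{1,(k_1,\kappa)}} \le C .
\]
Since $\eps_{1k}$ is Lipschitz, the integral diverges as $E \to a^+$. As $\gamma\psi$ is bounded in $H^{1/2}$, interpolation gives $\| \gamma\psi_{\kappa,E} \| \to 0$. This is the desired contradiction.
\end{proof}

\subsection{Irrational angles}

We prove Theorem~\ref{th:main}. Let $J$ be as in Lemma~\ref{lem:reduction}, and write
\[
    A(k,E) = T(E) + \sum_{m \neq 0} A_m(E) \re^{-\ri k \cdot m}, \qquad
    \varphi_K(k,E) := \sum_{0 < |m| \le K} \frac{\ri A_m(E)}{m_1} \re^{-\ri k \cdot m}.
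\]
The functions $T$ and $\varphi_K$ are real and analytic, and $A_m$ decays exponentially in $m$, uniformly in a complex neighborhood of $J$. The functions $e_m^K := \re^{\ri\varphi_K - \ri k \cdot m}$, $m \in \Lambda$, form an orthonormal basis of $L^2(\BZ)$. Since $\partial_{k_1} \varphi_K$ is the truncated Fourier series of $A - T$, we have
\begin{equation} \label{eq:quasimode}
    \| (D_E - T(E) - m_1) e_m^K \| \le C \re^{-\alpha K}, \qquad E \in J, \quad m \in \Lambda .
\end{equation}
In Steps 1 and 2, we only assume that $\beta_- = 0$.

\medskip

{\bf Step 1. Concentration of the spectral measures.} Let $K \to \infty$ along a sequence for which $\log \omega(K) = o(K)$. With $\alpha$ as in~\eqref{eq:quasimode}, set $\delta := \re^{-\alpha K/4}$ and $M := \delta^{-1/(d+1)}$. For $K$ large, we have $\omega(K) \ge M^{-1/2}$. Define
\[
    X := \big\{ (t,E) \in \R \times J : |t - T(E) - m_1| \le \delta \ \text{for some $m \in \Lambda$, $|m| \le M$} \big\},
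\]
and let $X_t \subset J$ and $X^E \subset \R$ be its sections.

Fix $G \in \cA$. For all integers $p$, we have $\| \varphi_K \|_{C^p} \le C_p/\omega(K)$, so $\| \re^{-\ri\varphi_K} \widehat G \|_{H^p} \le C_p \omega(K)^{-p}$. With $p = 4(d+1)$, we get
\[
    \Big( \sum_{|m| > M} |\bra e_m^K, \widehat G \ket|^2 \Big)^{1/2} \le C (M\omega(K))^{-p} \le C\delta^2 .
\]
For $|m| \le M$, \eqref{eq:quasimode} gives $\| \1_{\R \setminus X^E}(D_E) e_m^K \| \le C\delta^3$. In addition, $\sum_{|m| \le M} |\bra e_m^K, \widehat G \ket| \le CM^{d/2} \le C\delta^{-1}$. Altogether, $\| \1_{\R \setminus X^E}(D_E) \widehat G \| \le C\delta^2$. Reading~\eqref{eq:duality} as an equality of measures on $\R \times J$, we obtain
\begin{equation} \label{eq:concentration}
    \int_\R \| P_t(J \setminus X_t) G(t) \|^2 \, \rd t \le C\delta^4 .
\end{equation}

It follows that $T$ is not constant. Otherwise, $X_t$ would be empty for $t$ outside a set of measure $O(M^d\delta) = o(1)$, and~\eqref{eq:concentration} would give $\int \| P_t(J) F(t) \|^2 \rd t = 0$. This contradicts~\eqref{eq:duality}, since $\widehat F > 0$. So $T'$ has finitely many zeros in $J$.

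\medskip

{\bf Step 2. Absence of absolutely continuous spectrum.} In this step, we may replace $J$ by a compact subinterval on which $T' \neq 0$. Each $X_t$ is then a union of $O(M^d)$ intervals of length $O(\delta)$.

Fix any $t_0 \in \R$. By~\eqref{eq:concentration}, there is $t \in [t_0, t_0 + \delta^3]$ with $\| P_t(J \setminus X_t) G(t) \|^2 \le C\delta$. Let $Y$ be the $\delta$-neighborhood of $X_t \cup \partial J$, so that $|Y| \le CM^d\delta \to 0$. Choose a smooth function $0 \le \chi \le 1$, supported in $J \setminus X_t$, equal to $1$ on $J \setminus Y$, and with $\| \chi \|_{H^2} \le C\delta^{-2}$. Writing $\chi$ as a Fourier integral and using Duhamel's formula, we get
\[
    \| \chi(H^D(t)) - \chi(H^D(t_0)) \| \le C \| \chi \|_{H^2} \| V_t - V_{t_0} \|_\infty \le C\delta .
\]
Therefore
\[
    \| P_{t_0}(J \setminus Y) G(t_0) \| \le \| \chi(H^D(t_0)) G(t_0) \| \le C\delta^{1/2} \to 0 .
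\]
Since $|Y| \to 0$, the spectral measure of $G(t_0)$ is singular on $J$. The vectors $G(t_0)$ are dense in $L^2(\R^d_+)$, and (i) follows.

\medskip

{\bf Step 3. Pure point spectrum.} We go back to the original interval $J$, and assume that $\beta_+ = 0$. Then $\varphi_K$ converges to a function $\varphi$, which is holomorphic and bounded in a complex neighborhood of $\BZ \times J$. The functions $\re^{\ri\varphi - \ri k \cdot m}$ form an orthonormal basis of eigenvectors of $D_E$, with eigenvalues $T(E) + m_1$. Set $\ell_E(G) := \bra \re^{\ri\varphi}, \widehat G \ket$. The numbers $\ell_E(U_m G)$ are the Fourier coefficients of $\re^{-\ri\varphi} \widehat G$. In particular, $\ell_E \neq 0$ for all $E \in J$, and
\begin{equation} \label{eq:ell_decay}
    |\ell_E(U_m G)| \le C \re^{-\alpha|m|} \| G \|_* .
\end{equation}
Formula~\eqref{eq:duality} now reads
\[
    \int_B \| P_t(I) G(t) \|^2 \, \rd t = \sum_{m \in \Lambda} \int_I \1_B(T(E) + m_1) \, |\ell_E(U_{-m} G)|^2 \, \rd E .
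\]
Let $J' \subset J$ be an open interval on which $T' \neq 0$, and let $\chi \in C_c(J')$. Changing variables, we get, for almost every $t$,
\begin{equation} \label{eq:expansion}
    \bra G(t), \chi(H^D(t)) G(t) \ket = \sum_{m \,:\, t - m_1 \in T(J')} \chi(E_m) \frac{|\ell_{E_m}(U_{-m} G)|^2}{|T'(E_m)|},
\end{equation}
where $E_m \in J'$ solves $T(E_m) = t - m_1$. The series converges uniformly by~\eqref{eq:ell_decay}, so both sides are continuous in $t$. Hence~\eqref{eq:expansion} holds for \emph{all} $t$. The spectrum of $H^D(t)$ in $J'$ is thus pure point, and carried by the energies $E_m$. These are pairwise distinct, since $m \mapsto m_1$ is injective.

Taking $t = T(E)$ and looking at the atom at $E \in J'$, we find
\begin{equation} \label{eq:atom}
    |\ell_E(G)|^2 = |T'(E)| \, \| P_{T(E)}(\{E\}) G(T(E)) \|^2, \qquad G \in \cA.
\end{equation}
By continuity, $|\ell_E(G)|^2 \le |T'(E)| \, \| G(T(E)) \|^2$ on all of $J$. Since $\ell_E \neq 0$, the derivative $T'$ has no zero in $J$. Shrinking $J$ slightly, we may assume that~\eqref{eq:atom} holds on $J$. It shows that $P_{T(E)}(\{E\})$ has rank one, and that there is a unique normalized eigenfunction $\psi_E$ of $H^D(T(E))$, with eigenvalue $E$, such that
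\begin{equation} \label{eq:ell_psi}
    \ell_E(G) = |T'(E)|^{1/2} \bra \psi_E, G(T(E)) \ket, \qquad G \in \cA.
\end{equation}
By~\eqref{eq:covariance}, each $E_m$ is a simple eigenvalue of $H^D(t)$, with eigenfunction $\tau_{m'} \psi_{E_m}$.

By~\eqref{eq:ell_psi}, the map $E \mapsto \psi_E$ is weakly continuous, hence continuous, as $\| \psi_E \| = 1$. We divide the identity
\[
    (E - E') \bra \psi_{E'}, \psi_E \ket = \bra \psi_{E'}, (V_{T(E)} - V_{T(E')}) \psi_E \ket
\]
by $E - E'$ and let $E' \to E$. With~\eqref{eq:Rellich}, this gives $T'(E) \| \gamma\psi_E \|^2 = 1$, so $T' > 0$.

\medskip

{\bf Step 4. Exponential decay.} We apply~\eqref{eq:ell_decay} to $G(t) = \re^{-t^2} v$, with $v$ supported in $B(0, \sqrt d + 2)$. Together with~\eqref{eq:ell_psi} for $U_m G$, this gives, uniformly in $E \in J$,
\[
    \| \psi_E \|_{L^2(B(m', \sqrt d + 2))} \le C \re^{-\alpha|m|} \quad \text{for all $m \in \Lambda$ with $|m_1| \le \sqrt d$}.
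\]
The corresponding balls $B(m', \sqrt d + 1)$ cover the slab $\{ 0 < x_1 < 1 \}$. By elliptic regularity, $\re^{\alpha|x|} \psi_E$ and $\re^{\alpha|x|} \nabla\psi_E$ are bounded in $L^2$ of this slab, for a smaller $\alpha$.

To leave the slab, we argue as in~\cite[Section 3.2]{G}. Let $\zeta(x_1)$ be smooth, equal to $0$ for $x_1 < \frac12$ and to $1$ for $x_1 > 1$. On the whole space,
\[
    (-\Delta + V_{T(E)} - E)(\zeta\psi_E) = -2\zeta' \partial_1\psi_E - \zeta'' \psi_E,
\]
and the right side is supported in the slab. By the Combes--Thomas argument, the bulk resolvent is bounded on $L^2(\re^{2\alpha|x|} \rd x)$ for $\alpha$ small. Hence $\| \re^{\alpha|x|} \psi_E \| \le C$ on $J$.

\medskip

{\bf Step 5. Conclusion.} By Step~3, $T(E) + \Lambda_1$ is the set of all $t$ for which $E$ is an eigenvalue of $H^D(t)$. On the overlap of two intervals $J$, the difference of the two functions $T$ is therefore continuous with values in the countable set $\Lambda_1$, hence constant. Replacing $(T,\psi_E)$ by $(T + m_1, \tau_{m'}\psi_E)$ only relabels the eigenfunctions. So the local constructions can be glued along a locally finite chain of intervals covering $g$.

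Finally, expanding in the eigenbasis, the norm in~\eqref{eq:dynamical} is at most
\[
    C \sum_{m \,:\, t - m_1 \in T(J)} \re^{-\alpha|x - m'|} \re^{-\alpha|z - m'|} .
\]
The points $m$ in this sum lie in a slab of fixed width, so each unit ball contains a bounded number of the points $m'$. The sum is at most $C\re^{-\alpha|x-z|/2}$, and Theorem~\ref{th:main} is proved.

\subsection{Dimension two}

We prove Theorem~\ref{th:2d}. If $\tan\theta$ is irrational, $\omega$ is a positive step function which decreases to $0$. Let $K > 2$ be one of its jumps, and let $\tilde m$ and $m$ realize $\omega(K)$ and $\omega(K^-)$ respectively. Then $|m| < |\tilde m| = K$ and $|\tilde m_1| < |m_1|$, so $m$ and $\tilde m$ are not collinear. This gives
\[
    1 \le |\det(m,\tilde m)| \le 2K |m_1| \le 2K \omega(K-1).
\]
Hence $\beta_- = 0$, and the first two claims follow from Theorem~\ref{th:main}.

For the last one, we use a Baire argument in the spirit of Simon~\cite{S95}. Let $(v_j)$ be an orthonormal basis of $L^2(\R^2_+)$, and let $\mu_{\theta,t} := \sum_j 2^{-j} \bra v_j, P_t(\cdot) v_j \ket$, computed at the angle $\theta$. By strong resolvent continuity, $\theta \mapsto \mu_{\theta,t}$ is weakly continuous. Let $\chi$ be a continuous function which is positive on $g$ and zero elsewhere, and set
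\[
    w(\theta) := \inf_{n \ge 1} \int_\R \re^{-t^2} \iint \chi(E)\chi(E') \re^{-n|E - E'|} \mu_{\theta,t}(\rd E) \mu_{\theta,t}(\rd E') \, \rd t .
\]
As $n \to \infty$, the double integral decreases to $\sum_E \chi(E)^2 \mu_{\theta,t}(\{E\})^2$. So $w(\theta) = 0$ if and only if, for almost every $t$, the operator $H^D(t)$ has no eigenvalue in $g$. The function $w \ge 0$ is an infimum of continuous functions, so its zeros form a $G_\delta$ set, which is dense by Lemma~\ref{lem:rational}. Removing the countably many commensurate angles leaves a dense $G_\delta$ set. For these angles there is no absolutely continuous spectrum in $g$ either, which concludes the proof.

\appendix

\section{The rank of the averaged spectral density}
\label{append:rank}

We prove Lemma~\ref{lem:rank}. Fix $E \in g$, and write $N := \cN(g)$, $q := q_E$ and $I := [E - \eps, E + \eps]$, with $\eps \to 0$. For $F \in \cA$, we introduce the approximate edge states, their residuals and their superposition,
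\begin{gather*}
    w_F(t) := \frac{1}{2\eps} \tau_{t\be_1} P_t(I) F(t), \qquad
    r_F(t) := \frac{1}{2\eps} \tau_{t\be_1} (H^D(t) - E) P_t(I) F(t), \\
    u_F := \int_\R w_F(t) \, \rd t .
\end{gather*}
The function $w_F(t) \in H^1(\R^d)$ vanishes for $x_1 \le t$, and
\begin{equation} \label{eq:test}
    q(\phi, w_F(t)) = \bra \phi, r_F(t) \ket \quad \text{if $\phi \in H^1(\R^d)$ has zero trace on $\{x_1 = t\}$}.
\end{equation}
We have $w_{U_m F}(t) = \tau_m w_F(t - m_1)$, and similarly for $r_F$. So $u_{U_m F} = \tau_m u_F$, and the constants in Steps 1 and 2 are unchanged when $F$ is replaced by $U_m F$.

\medskip

{\bf Step 1. The form $q$ almost vanishes on the functions $u_F$.} By~\eqref{eq:def_form} applied to $F$ and $tF$, we have $\int (1 + t^2) \| w_F(t) \|^2 \rd t \le C/\eps$. Hence
\begin{equation} \label{eq:w_L2}
    \sum_{j \in \Z} \Big( \int_j^{j+1} \| w_F(t) \|^2 \, \rd t \Big)^{1/2} \le C\eps^{-1/2}.
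\end{equation}
Since $\| w_F(t) \|_{H^1} \le C \| w_F(t) \|$ and $\| r_F(t) \| \le \eps \| w_F(t) \|$, we get
\begin{equation} \label{eq:w_r}
    \int_\R \| w_F(t) \|_{H^1} \, \rd t \le C\eps^{-1/2}, \qquad \int_\R \| r_F(t) \| \, \rd t \le C\eps^{1/2}.
\end{equation}
Let $\phi \in H^1(\R^d)$. We write $\phi^\flat(t) = \phi^\flat(j) + \int_j^t (\partial_1\phi)^\flat(s) \, \rd s$. By~\eqref{eq:Wegner} and Minkowski's inequality,
\[
    \Big( \int_j^{j+1} \| P_t(I) \phi^\flat(t) \|^2 \, \rd t \Big)^{1/2} \le C\eps^{1/2} \| \phi \|_{H^1}.
\]
As $|\bra \phi, w_F(t) \ket| \le \| P_t(I) \phi^\flat(t) \| \, \| w_F(t) \|$, this bound and~\eqref{eq:w_L2} give
\[
    \int_\R |\bra \phi, w_F(t) \ket| \, \rd t \le C \| \phi \|_{H^1}.
\]
The function $W_F(t) := \int_t^\infty w_F(s) \, \rd s$ is therefore bounded by $C$ in $H^{-1}$, and by $C\eps^{-1/2}$ in $H^1$. By interpolation, $\| W_F(t) \| \le C\eps^{-1/4}$ for all $t$.

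We now split the double integral $q(u_F,u_G) = \iint q(w_F(s), w_G(t)) \, \rd s \, \rd t$ into the regions $s > t$ and $s < t$. Using~\eqref{eq:test} in each of them, and then~\eqref{eq:w_r}, we obtain
\begin{equation} \label{eq:neutral}
    q(u_F,u_G) = \int_\R \big( \bra W_F(t), r_G(t) \ket + \bra r_F(t), W_G(t) \ket \big) \, \rd t = O(\eps^{1/4}).
\end{equation}

\medskip

{\bf Step 2. Recovering $[\cdot,F]_E$ from $u_F$.} Let $G \in \cA$, and set $\Psi(t) := (-\Delta + V_t - E)^{-1} G(t)$, where the resolvent is taken on $L^2(\R^d)$. The map $t \mapsto \Psi(t) \in H^2(\R^d)$ is $C^1$, and has Gaussian decay together with its derivative. By the trace theorem, the function
\[
    \phi_G(t,y) := \Psi(t)(0,y), \qquad (t,y) \in \R \times \R^{d-1},
\]
belongs to $H^1(\R^d)$. It does not depend on $\eps$, and $\tau_{t\be_1} \Psi(t) - \phi_G$ has zero trace on $\{x_1 = t\}$. By~\eqref{eq:test},
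\begin{align*}
    \bra \tau_{t\be_1} G(t), w_F(t) \ket & = q(\tau_{t\be_1} \Psi(t), w_F(t)) \\
    & = q(\phi_G, w_F(t)) + \bra \tau_{t\be_1} \Psi(t) - \phi_G, r_F(t) \ket .
\end{align*}
Integrating in $t$ gives
\begin{equation} \label{eq:recover}
    \frac{1}{2\eps} \int_I [G,F]_\lambda \, \rd\lambda = q(\phi_G, u_F) + O(\eps^{1/2}).
\end{equation}

\medskip

{\bf Step 3. Counting dimensions.} The Fourier transform of a Gaussian does not vanish, so the periodizations of the functions of $\cG$ are dense in $L^2(\WS)$. Choose $f^1, \dots, f^N \in \cG$ whose Bloch transforms at $k = 0$ are close to the first $N$ normalized eigenfunctions of the fiber $H_0$. For $C$ large, we have
\[
    H_k - E + C \sum_{j=1}^N | f^j_k \ket \bra f^j_k | \ge c > 0
\]
at $k = 0$, hence for all $k$ in a small ball $B$. Since $\| u \|_{H^1}^2 \le q(u,u) + C \| u \|^2$, we deduce that
\begin{equation} \label{eq:coercive}
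    c \| u \|_{H^1}^2 \le q(u,u) + C \sum_{j=1}^N \int_\BZ |\bra f^j_k, u_k \ket|^2 \, \rd k
\end{equation}
for all $u \in H^1(\R^d)$ such that $u_k = 0$ for $k \notin B$.

Let $F_0, \dots, F_N \in \cA$. The $N \times (N+1)$ matrix $\big( \Gamma_{(f^j)^\flat, F_i}(k,E) \big)_{j,i}$ is smooth in $k$, and has constant rank on some smaller ball in $B$. So there is a smooth map $k \mapsto (c_i(k)) \in \C^{N+1}$, supported in $B$ and not identically zero, with
\begin{equation} \label{eq:kernel}
    \sum_{i=0}^N \Gamma_{(f^j)^\flat, F_i}(k,E) \, c_i(k) = 0, \qquad 1 \le j \le N, \quad k \in \BZ .
\end{equation}
We write $c_i(k) = \sum_m c_{i,m} \re^{-\ri k \cdot m}$, with summable coefficients, and set
\[
    u := \sum_{i,m} c_{i,m} \, \tau_m u_{F_i} .
\]
By~\eqref{eq:Bloch}, $u_k = 0$ for $k \notin B$. By~\eqref{eq:neutral}, $q(u,u) \to 0$ as $\eps \to 0$. By~\eqref{eq:Bloch}, \eqref{eq:def_form} and~\eqref{eq:kernel},
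\[
    \bra f^j_k, u_k \ket = \frac{1}{2\eps} \int_I \sum_{i=0}^N \Gamma_{(f^j)^\flat, F_i}(k,\lambda) \, c_i(k) \, \rd\lambda \xrightarrow[\eps \to 0]{} 0,
\]
uniformly in $k$. It follows from~\eqref{eq:coercive} that $u \to 0$ in $H^1(\R^d)$. Together with~\eqref{eq:recover} and~\eqref{eq:decay}, this gives
\[
    \sum_{i,m} c_{i,m} [G, U_m F_i]_E = \lim_{\eps \to 0} q(\phi_G, u) = 0 \qquad \text{for all $G \in \cA$}.
\]
We take $G = U_l F_j$, with $l \in \Lambda$ and $0 \le j \le N$. We find that all Fourier coefficients of $\sum_i \Gamma_{F_j,F_i}(k,E) c_i(k)$ vanish. So the determinant of $\big( \Gamma_{F_j,F_i}(k,E) \big)_{0 \le i,j \le N}$ is zero on a non-empty open set of $k$, hence on $\BZ$ by analyticity. Since $F_0, \dots, F_N$ are arbitrary and the form is Hermitian, its rank is at most $N$.

\end{document}
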